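# Root-n Sampling, Limit Laws and Subsampling for Optimization Functionals of Graphons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Modularity, maximum cut and the profile likelihood of a block model are maxima over all labelings of the vertices of a network. We prove that, for every square-integrable kernel, a sample of $n$ vertices determines such quantities to within $O(n^{-1/2})$. This rate is optimal; to our knowledge the best general rate was $n^{-1/4}$. In particular, $O(\varepsilon^{-2})$ vertices, in place of $O(\varepsilon^{-4})$, suffice to estimate Max-Cut and every dense constraint satisfaction problem of fixed arity and alphabet. We then identify the limit law, a supremum of a Gaussian process, with no assumption of smoothness, finite rank or a unique optimum. For sparse graphons we give conditions under which vertex subsampling is valid. We also construct subsampling confidence intervals that are valid for every bounded sparse graphon whose average degree diverges.

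## 1. Introduction

Lunde and Sarkar (2019) reduced inference for a network statistic to a question of weak convergence. If the statistic, centered at its population value, has the same limit law on the graph and on its induced subgraphs, then subsampling is valid. They asked which functionals have such a limit, and they treated the eigenvalues of finite-rank graphons.

We answer this question for statistics defined by optimizing over vertex labelings. The difficulty is overfitting. The optimization has one free parameter per vertex, and the available general bounds on the resulting bias are far larger than the standard deviation.

### 1.1 Sparse Graphons and Optimization Functionals

Let $w\ge0$ be a bounded symmetric function on $[0,1]^2$ with integral one, and let $\xi_1,\dots,\xi_n$ be independent and uniform on $[0,1]$. Let $W_n$ have entries $w(\xi_i,\xi_j)$ off the diagonal and zeros on it. Given $\xi$, the adjacency matrix $A$ has independent Bernoulli entries above the diagonal and mean $\rho_nW_n$, where $\rho_nw\le 1$. Write $d=n\rho_n$.

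Fix $q\ge2$. For a symmetric $n\times n$ matrix $B$ and $\sigma\in[q]^n$, put
$$\pi_a(\sigma)=\frac1n\#\{i:\sigma_i=a\},\qquad M_{ac}(B,\sigma)=\frac1{n^2}\sum_{i,j}B_{ij}\mathbb 1(\sigma_i=a,\sigma_j=c).$$
Given an objective $F$, define
$$\Theta(B)=\max_{\sigma\in[q]^n}F\big(\pi(\sigma),M(B,\sigma)\big),\qquad \hat\theta_n=\Theta(A).$$
For graph statistics we let $F$ depend on $M$ only through $\bar M=M/\sum_{a,c}M_{ac}$, with $F=0$ if the sum is not positive. Then $\rho_n$ need not be known. Three examples are:

- modularity, $F=\sum_a\{\bar M_{aa}-(\sum_c\bar M_{ac})^2\}$;
- maximum $q$-cut, $F=1-\sum_a\bar M_{aa}$;
- the block model profile likelihood (Bickel and Chen, 2009), in the sparse form $F=\sum_{a,c}\bar M_{ac}\log(\bar M_{ac}/\pi_a\pi_c)$.

A *soft labeling* is a measurable map $f$ from $[0,1]$ to the probability vectors on $[q]$. It is *hard* if its values are almost everywhere basis vectors. The parameter $\theta(w)$ is the maximum of $F$ over soft labelings, with $\pi_a=\int f_a$ and $M_{ac}=\iint w(x,y)f_a(x)f_c(y)\,dx\,dy$.

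### 1.2 Overview of Main Results

Theorem 2.1 shows that the set of attainable values of any polynomial labeling statistic converges at rate $n^{-1/2}$. This set need not be convex. The proof lifts it to a convex set in a Hilbert space built from both the population and the sample, where duality applies.

Theorem 2.4 shows that, up to an arbitrarily small multiple of $n^{-1/2}$, the sample matters only through finitely many cell counts. This yields the limit law in Theorem 3.1, and Theorem 3.2 transfers that law to the observed graph. Theorem 4.1 gives confidence intervals for $\theta(w)$ at every diverging degree in the sparse regime. All proofs are in the Appendix.

### 1.3 Related Work on Sampling and Network Inference

Goldreich, Goldwasser and Ron (1998) showed that the maximum cut density can be estimated within $\varepsilon$ from $\mathrm{poly}(1/\varepsilon)$ vertices. Alon et al. (2003) obtained $O(\varepsilon^{-4}\log(1/\varepsilon))$ for constraint satisfaction problems. Rudelson and Vershynin (2007) removed the logarithm for arity two, and Mathieu and Schudy (2008) removed it for every arity. The graphon counterpart is the First Sampling Lemma, with error $O(n^{-1/4})$ (Borgs et al., 2008; Lovász, 2012, Chapter 10). The sets we study generalize the quotient sets of Borgs et al. (2012).

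The closest earlier result is that of Rudelson and Vershynin. Using symmetrization and a comparison inequality, they bound the cut norm of a random submatrix by a constant multiple of the original cut norm plus $O(n^{-1/2})$. We use these two tools as well. The new step is the convex lifting, which loses no multiplicative constant and handles all labeling problems at once.

Other ingredients also have precedents. Support functions are the classical tool for random convex sets (Giné, Hahn and Zinn, 1983). Ghost samples for data-dependent classes appear in Cannon et al. (2002). Limits of optimal values through Danskin's theorem go back to Shapiro (1991).

Network limit theory covers subgraph counts (Bickel, Chen and Levina, 2011), eigenvalues (Chatterjee and Huang, 2024; Aalipur, 2026) and degree distributions (Lunde and Lahiri, 2026). Cao (2021) treats optimization problems with a correlation decay property at bounded degree, centered at their finite-sample means. We know of no earlier general limit law for $\hat\theta_n$ centered at $\theta(w)$.

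## 2. General Theorems for Vertex Sampling

### 2.1 Notation

Let $\mu$ be Lebesgue measure on $[0,1]$ and $\mu_n$ the empirical measure of $\xi_1,\dots,\xi_n$. Put $\mathcal Y=[0,1]\times[q]$. For a finite measure $\lambda$ on $[0,1]$, let $\lambda^\#$ be its product with counting measure on $[q]$. Let $f\lambda$ be the measure on $\mathcal Y$ with density $f_a(x)$ relative to $\lambda^\#$.

Fix $r\ge2$. A *kernel* is a symmetric Borel map $U:\mathcal Y^r\to\mathbb R^m$. By convention it vanishes on the diagonal, meaning whenever two arguments have the same position in $[0,1]$. Write $\|U\|_\lambda$ for its norm in $L^2((\lambda^\#)^r)$, and assume $\|U\|:=\|U\|_\mu<\infty$. Define
$$\Gamma(f,\lambda)=\int U\,d(f\lambda)^r,\qquad \mathcal S(\lambda)=\{\Gamma(f,\lambda):f\text{ soft}\}.$$
Abbreviate $\Gamma(f)=\Gamma(f,\mu)$ and $\mathcal S=\mathcal S(\mu)$.

Soft labelings form a weakly compact metrizable subset of $L^2$. The map $\Gamma$ is weakly continuous, as one sees by approximating $U$ with step functions. Hence $\mathcal S$ is compact.

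The values attained by hard labelings of the sample form the set
$$\mathcal S_n=\{\Gamma_n(\sigma):\sigma\in[q]^n\},\qquad \Gamma_n(\sigma)=n^{-r}\sum_{i_1,\dots,i_r}U\big((\xi_{i_1},\sigma_{i_1}),\dots,(\xi_{i_r},\sigma_{i_r})\big).$$
We write $d_H$ for Hausdorff distance, using the Euclidean norm on $\mathbb R^m$.

### 2.2 The Optimal Sampling Rate

**Theorem 2.1 (Root-$n$ Sampling).** *For every kernel and every $n$,*
$$\mathbb E\,d_H(\mathcal S_n,\mathcal S)\le 5r\,3^{r/2}\,\frac{\|U\|}{\sqrt n}.$$
*The same bound holds with $\mathcal S(\mu_n)$ in place of $\mathcal S_n$.*

A constraint satisfaction problem on $N$ variables assigns a payoff $\phi_{\mathbf i}:[q]^r\to\mathbb R$ to each ordered tuple $\mathbf i$ of $r$ distinct variables. For $S\subseteq[N]$, let $\operatorname{val}(S)$ be the maximum, over labelings of $S$, of the average payoff of the tuples in $S$. Let $\|\phi\|^2$ be the average over $\mathbf i$ of $\sum_{a\in[q]^r}\phi_{\mathbf i}(a)^2$.

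**Corollary 2.2 (Dense Constraint Satisfaction).** *If $S$ is a uniform $n$-subset of $[N]$, with $r\le n\le N$, then*
$$0\le\mathbb E\operatorname{val}(S)-\operatorname{val}([N])\le C_r\|\phi\|/\sqrt n .$$
*For payoffs bounded by one, $n=O_r(q^r\varepsilon^{-2})$ variables give error at most $\varepsilon$ with probability at least $0.99$.*

For an $n\times n$ matrix, write $\|B\|_\square=n^{-2}\max_{S,T}|\sum_{S\times T}B_{ij}|$ and $\|B\|_2^2=n^{-2}\sum B_{ij}^2$. For a function on $[0,1]^2$, write $\|u\|_\square=\sup_{S,T}|\int_{S\times T}u|$.

**Corollary 2.3 (Optimal First Sampling Lemma).** *Let $u\in L^2([0,1]^2)$ be symmetric, and let $u[\xi]$ be the matrix $(u(\xi_i,\xi_j))$ with zero diagonal. Then*
$$\mathbb E\,\big|\|u[\xi]\|_\square-\|u\|_\square\big|\le50\,\|u\|_2/\sqrt n .$$

The exponent cannot be improved. In a complete bipartite graph with parts of relative sizes $1/3$ and $2/3$, the maximum cut density and the cut norm of a sample both fluctuate on the scale $n^{-1/2}$.

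### 2.3 Sampling as Reweighting

Let $\mu_{n,k}$ be the histogram of the sample on the $2^k$ dyadic cells of length $2^{-k}$. It gives a cell $I$ the mass $\mu_n(I)$, spread uniformly. Thus $\mu_{n,0}=\mu$.

**Theorem 2.4 (Reduction to Cell Counts).** *For every kernel,*
$$\lim_{k\to\infty}\limsup_{n\to\infty}\sqrt n\;\mathbb E\,d_H\big(\mathcal S(\mu_n),\mathcal S(\mu_{n,k})\big)=0 .$$

The kernel itself is not discretized here. Doing so would create a bias that does not decay with $n$.

## 3. Weak Convergence of Optimization Functionals

### 3.1 The Limit Law

**Assumption 1.** The objective $F:\mathbb R^m\to[-\infty,\infty)$ is upper semicontinuous at each point of $\mathcal S$. It is finite and continuously differentiable on an open set containing all of its maximizers in $\mathcal S$.

Modularity and maximum $q$-cut satisfy this for every graphon. The profile likelihood, restricted to $\min_a\pi_a\ge\pi_0>0$, satisfies it when its maximizers have all $\pi_a>\pi_0$ and all $M_{ac}>0$.

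Let $\theta=\max_{\mathcal S}F$ and $\mathcal M=\{f:F(\Gamma(f))=\theta\}$. For $f\in\mathcal M$, put
$$h_f(x,a)=r\,\nabla F(\Gamma(f))\cdot\int U((x,a),\cdot)\,d(f\mu)^{r-1},\qquad \psi_f(x)=\max_a h_f(x,a).$$
Let $\mathbb G$ be the centered Gaussian process on $L^2(\mu)$ with covariance $\operatorname{Cov}(\psi(\xi_1),\psi'(\xi_1))$. Define
$$Z=\sup_{f\in\mathcal M}\mathbb G(\psi_f),$$
where the supremum runs over a countable $L^2$-dense set of the functions $\psi_f$. Let $J$ be the distribution function of $Z$.

**Theorem 3.1 (Limit Law).** *For every kernel and every $F$ satisfying Assumption 1, $Z$ is integrable and*
$$\sqrt n\,\Big(\max_{\mathcal S_n}F-\theta\Big)\rightsquigarrow Z .$$

The limit is Gaussian if all maximizers have the same $\psi_f$. For the objectives of Section 1.1, this holds when the maximizer is unique up to renaming the labels.

### 3.2 Sparse Graphons

The functionals of Section 1.1 correspond to $r=2$ and
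$$U((x,a),(y,c))=\tfrac12\big(e_a+e_c,\ w(x,y)(e_ae_c^\top+e_ce_a^\top)\big),$$
with values in the product of $\mathbb R^q$ and the symmetric $q\times q$ matrices. The diagonal convention changes $\pi(\sigma)$ by $O(1/n)$, which is negligible. Theorem 3.1 therefore describes $\Theta(W_n)$. The observed statistic $\Theta(A)$ can also overfit the edge noise.

For hard $f^*$, write $\operatorname{dist}(f,f^*)=\int(1-f\cdot f^*)\,d\mu$. This is half the $L^1$ distance.

**Theorem 3.2 (Weak Convergence for the Observed Graph).** *Suppose that Assumption 1 holds, that every $f\in\mathcal M$ is hard, and that one of the following conditions holds.*

*A. (Dense) $\liminf\rho_n>0$.*

*B. (Sparse) The set $\mathcal M$ is finite. For some $c>0$ and $\kappa\ge1$, all soft $f$ satisfy*
$$\theta-F(\Gamma(f))\ge c\,\operatorname{dist}(f,\mathcal M)^\kappa,$$
*and $\rho_nn^{1/\kappa}/\log n\to\infty$.*

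*Then $\hat\theta_n=\Theta(W_n)+o_P(n^{-1/2})$ and $\sqrt n(\hat\theta_n-\theta)\rightsquigarrow Z$.*

Hardness cannot be dropped. For modularity with $w\equiv1$ we have $\theta=Z=0$, whereas $\hat\theta_n$ has order $d^{-1/2}$ when $d\to\infty$ and $\rho_n\le1/2$ (McDiarmid and Skerman, 2020).

**Example 3.3 (A gap between labels).** Suppose that for each $f\in\mathcal M$, the largest value of $h_f(x,\cdot)$ exceeds the others by an amount bounded away from zero. Block models without ties have this property. A first-order expansion gives linear decay of the objective near each maximizer. Compactness then gives Condition B with $\kappa=1$, so $d/\log n\to\infty$ suffices.

**Example 3.4 (No block structure).** Take modularity with $q=2$ and $w(x,y)=1+(2x-1)(2y-1)$. With $s=f_1-f_2$, the objective is $\frac12\{\int(2x-1)s(x)\,dx\}^2$, and the growth condition holds with $\kappa=2$. If $\rho_n\sqrt n/\log n\to\infty$, then $\sqrt n(\hat\theta_n-1/8)\rightsquigarrow N(0,1/48)$.

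**Example 3.5 (A continuum of optima).** Take modularity with $q=2$, $w(x,y)=1+\cos2\pi(x-y)$ and constant $\rho_n$. The maximizers are the partitions into half circles, and
$$\sqrt n\,(\hat\theta_n-2/\pi^2)\rightsquigarrow\frac2\pi\sup_t\mathbb G\big(|\cos2\pi(\cdot-t)|\big).$$

Without conditions on the maximizers, Theorem 2.1 still gives the minimax rate.

**Proposition 3.6 (Minimax Rate).** *For modularity, and $1/n\le\rho_n\le1/4$,*
$$\frac c{\sqrt{n\rho_n}}\le\inf_T\sup_{w\le2}\mathbb E|T(A)-\theta(w)|\le\sup_{w\le2}\mathbb E|\hat\theta_n-\theta(w)|\le\frac{C_q}{\sqrt{n\rho_n}} .$$

### 3.3 On Subsampling Optimization Functionals

Write $B[S]$ for a principal submatrix, and define
$$L_{n,b}(t;B)=\binom nb^{-1}\sum_{|S|=b}\mathbb 1\big(\sqrt b\,\{\Theta(B[S])-\hat\theta_n\}\le t\big).$$
We use the following case of the vertex subsampling theorem of Lunde and Sarkar. Let $b\to\infty$ with $b=o(n)$. If $\sqrt n(\hat\theta_n-\theta)$ and $\sqrt b\{\Theta(A[\{1,\dots,b\}])-\theta\}$ have the same continuous limit law $J$, then $\sup_t|L_{n,b}(t;A)-J(t)|\to0$ in probability. Applying Theorem 3.2 at sizes $n$ and $b$ verifies these hypotheses.

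**Corollary 3.7.** *Assume the conditions of Theorem 3.2, that $J$ is continuous, and that $b\to\infty$ with $b=o(n)$. Under Condition B, assume also $\rho_nb^{1/\kappa}/\log b\to\infty$. Then $\sup_t|L_{n,b}(t;A)-J(t)|\to0$ in probability.*

## 4. On the Validity of Subsampling at Every Diverging Degree

Two modifications remove the conditions of Theorem 3.2.

First, we subsample a denoised matrix. Put $\hat\rho=n^{-2}\sum A_{ij}$. Let $\hat P$ minimize $\|B\|_2$ over symmetric matrices $B$ with zero diagonal such that
$$\|B-A\|_\square\le4\sqrt{\hat\rho/n}.$$
A related cut norm estimator appears in Borgs et al. (2021). Let $\hat c(\beta)$ be the $\beta$-quantile of $L_{n,b}(\cdot\,;\hat P)$.

Second, we bracket the effect of the edge noise. Assign each edge to $A^{(1)}$ or $A^{(2)}$ by a fair coin. Let $\check\sigma$ be an optimal labeling for $A^{(1)}$, and put
$$\check\theta_n=F\big(\pi(\check\sigma),M(A^{(2)},\check\sigma)\big).$$
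Pairing in-sample and held-out values is familiar from stochastic programming (Mak, Morton and Wood, 1999). For $\eta\ge0$, define
$$I_n=\left[\check\theta_n-\frac{\hat c(1-\alpha/2)+\eta}{\sqrt n},\ \ \hat\theta_n-\frac{\hat c(\alpha/2)-\eta}{\sqrt n}\right].$$

**Theorem 4.1.** *Let $w$ be any bounded graphon, and let Assumption 1 hold. Suppose that $\rho_n\to0$, $b\to\infty$ and $b=o(n\rho_n)$. Then:*

***i.*** *$L_{n,b}(t;\hat P)\to J(t)$ in probability at every continuity point of $J$.*

***ii.*** *$\liminf P(\theta\in I_n)\ge1-\alpha$ for every $\eta>0$, and also for $\eta=0$ if $J$ is continuous. The length of $I_n$ is $O_P((n\rho_n)^{-1/2})$.*

***iii.*** *If the maximizers are hard and Condition B holds, the length is $O_P(n^{-1/2})$. If also $J$ is continuous and $\eta=0$, the coverage tends to $1-\alpha$.*

## 5. Discussion

Sampling vertices affects an optimization functional only at the parametric rate, however irregular the graphon is. Slower rates come from the edge noise, and Proposition 3.6 shows that this cost is unavoidable.

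Some limitations remain. We have not optimized the dependence on $q$ and $r$. The coverage in Theorem 4.1 is pointwise in $w$, and bounded average degree is not covered. Our procedures also use exact maximizers, which can be hard to compute.

## Appendix A: Proofs for Section 2

We use the Sudakov–Fernique inequality: if centered separable Gaussian processes satisfy $\mathbb E(X_s-X_t)^2\le\mathbb E(Y_s-Y_t)^2$ for all $s,t$, then $\mathbb E\sup X\le\mathbb E\sup Y$.

### A1. Proof of Theorem 2.1

Steps 1–4 hold for every $k\ge0$ and will be used again for Theorem 2.4. For a finite measure $\lambda$, let
$$\mathcal H(\lambda)=L^2\big((\lambda^\#)^{r-1};\mathbb R^m\big),\qquad \Phi(y)=U(y,\cdot),\qquad \Phi(\nu)=\int\Phi\,d\nu .$$
Given $\xi$, draw each $\xi_i'$ independently and uniformly from the level-$k$ cell containing $\xi_i$. Let $\mu_n'$ be the empirical measure of $\xi'$. Put
$$\lambda=\mu_n+\mu_{n,k},\qquad \bar\lambda=\mu_n+\mu_n'+\mu_{n,k}.$$

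**Step 1: A moment bound.** Suppose that $\|V\|<\infty$ and that $V$ is bounded on the diagonal. Then
$$\limsup_n\mathbb E\|V\|_{\bar\lambda}^2\le3^r\|V\|^2. \tag{1}$$
If $k=0$ and $V$ vanishes on the diagonal, this bound holds for every $n$.

To see this, write $\bar\lambda=n^{-1}\sum_i(\delta_{\xi_i}+\delta_{\xi_i'}+\upsilon_i)$, where $\upsilon_i$ is the uniform law on the cell of $\xi_i$. Expand $\bar\lambda^r$ into $3^rn^r$ terms of weight $n^{-r}$. Each term contributes the expectation of $\sum_{a\in[q]^r}|V|^2$ at $r$ random positions.

If the $r$ indices are distinct, these positions are independent and uniform. The other terms form a fraction $O(1/n)$. In each of them, either two positions coincide or the positions have joint density at most $2^{kr}$. Both claims follow. In particular, all the integrals below exist almost surely.

**Step 2: Lift to convex sets.** Let $\nu=f\mu_n$ and $\nu'=f'\mu_{n,k}$. By telescoping and the symmetry of $U$,
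$$\int U\,d\nu^r-\int U\,d\nu'^r=\sum_{j=0}^{r-1}\int\{\Phi(\nu)-\Phi(\nu')\}\,d(\nu^j\otimes\nu'^{\,r-1-j}).$$
Each measure on the right is a probability measure dominated by $(\lambda^\#)^{r-1}$. By Cauchy–Schwarz,
$$|\Gamma(f,\mu_n)-\Gamma(f',\mu_{n,k})|\le r\,\|\Phi(\nu)-\Phi(\nu')\|_{\mathcal H(\lambda)} .$$

The sets $\{\Phi(f\mu_n)\}_f$ and $\{\Phi(f'\mu_{n,k})\}_{f'}$ are bounded and convex in $\mathcal H(\lambda)$. A linear functional is maximized over either set by choosing the best label at each position. Their support functions at $g$ are therefore $\int\ell_g\,d\mu_n$ and $\int\ell_g\,d\mu_{n,k}$, where
$$\ell_g(x)=\max_a\langle\Phi(x,a),g\rangle .$$
By the separation theorem, the Hausdorff distance between bounded convex sets is the largest difference of their support functions on the unit ball. Hence
$$d_H\big(\mathcal S(\mu_n),\mathcal S(\mu_{n,k})\big)\le r\sup_{\|g\|_{\mathcal H(\lambda)}\le1}\Big|\int\ell_g\,d(\mu_n-\mu_{n,k})\Big|. \tag{2}$$

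**Step 3: Symmetrize.** The class of functions in (2) depends on $\xi$ but not on $\xi'$. Also $\mathbb E[\mu_n'\mid\xi]=\mu_{n,k}$. By Jensen's inequality, replacing the integrating measure $\mu_{n,k}$ by $\mu_n'$ can only increase the expected supremum.

Almost surely, the points $\xi_i'$ form a $\lambda$-null set. Setting $g=0$ whenever one of its arguments has such a position embeds $\mathcal H(\lambda)$ isometrically in $\mathcal H(\bar\lambda)$ and leaves $\ell_g$ unchanged. We may thus enlarge the supremum to the unit ball $\mathcal B$ of $\mathcal H(\bar\lambda)$. Inner products and norms of the vectors $\Phi(y)$ are from now on taken in this space, unless indicated otherwise.

Exchanging $\xi_i$ and $\xi_i'$ preserves the joint law of the two samples. It also preserves $\bar\lambda$, and hence the class $\{\ell_g:g\in\mathcal B\}$. With independent random signs $\epsilon_i$, we get
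$$\mathbb E\,d_H\big(\mathcal S(\mu_n),\mathcal S(\mu_{n,k})\big)\le\frac rn\,\mathbb E\sup_{g\in\mathcal B}\Big|\sum_i\epsilon_i\{\ell_g(\xi_i)-\ell_g(\xi_i')\}\Big| .$$
Let $\gamma_i$ be independent standard Gaussians, and put $X_g=\sum_i\gamma_i\{\ell_g(\xi_i)-\ell_g(\xi_i')\}$. Replacing signs by Gaussians costs a factor $\sqrt{\pi/2}$, by Jensen's inequality. Removing the absolute value costs a factor two, since $X_0=0$. Thus
$$\mathbb E\,d_H\big(\mathcal S(\mu_n),\mathcal S(\mu_{n,k})\big)\le\frac{r\sqrt{2\pi}}n\,\mathbb E\sup_{g\in\mathcal B}X_g. \tag{3}$$

**Step 4: Bound the increments.** Let $Y$ be the set of the $2nq$ points $(\xi_i,a)$ and $(\xi_i',a)$. The maximum of a vector is a 1-Lipschitz function. Conditionally on the two samples, we therefore have
$$\mathbb E_\gamma(X_g-X_{g'})^2\le2\sum_{y\in Y}\langle\Phi(y),g-g'\rangle^2. \tag{4}$$

**Step 5: Conclude for soft labelings.** Compare $X_g$ with $\sqrt2\,\langle\sum_y\gamma_y\Phi(y),g\rangle$, where the $\gamma_y$ are independent standard Gaussians. By (4) and Sudakov–Fernique,
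$$\mathbb E_\gamma\sup_gX_g\le\Big(2\sum_{y\in Y}\|\Phi(y)\|^2\Big)^{1/2}\le\sqrt{2n}\,\|U\|_{\bar\lambda}.$$
Take $k=0$. Then (1) and (3) give
$$\mathbb E\,d_H(\mathcal S(\mu_n),\mathcal S)\le2\sqrt\pi\,r\,3^{r/2}\|U\|/\sqrt n .$$

**Step 6: Round.** Given a soft $f$, draw the labels $\sigma_i$ independently from $f(\xi_i)$. Since $U$ vanishes on the diagonal, $\mathbb E_\sigma\Gamma_n(\sigma)=\Gamma(f,\mu_n)$. Changing $\sigma_i$ changes $\Gamma_n$ by at most $(2r/n)\max_a\|\Phi(\xi_i,a)\|_{\mathcal H(\mu_n)}$. The Efron–Stein inequality gives
$$\mathbb E_\sigma|\Gamma_n(\sigma)-\Gamma(f,\mu_n)|^2\le2r^2\|U\|_{\mu_n}^2/n. \tag{5}$$
Now $\mathcal S_n\subseteq\mathcal S(\mu_n)$ and $\mathbb E\|U\|^2_{\mu_n}\le\|U\|^2$. Hence $\mathbb E\,d_H(\mathcal S_n,\mathcal S(\mu_n))\le\sqrt2\,r\|U\|/\sqrt n$. Adding this to Step 5 proves the theorem. ∎

### A2. Proofs of Corollaries 2.2 and 2.3

For Corollary 2.2, restricting an optimal labeling of $[N]$ to $S$ gives the lower bound.

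For the upper bound, symmetrize $\phi$. This preserves all values and does not increase $\|\phi\|$. Let $U$ be the corresponding step kernel on $N$ equal intervals, set to zero when two arguments lie in the same interval. Put $\alpha_j=j(j-1)\cdots(j-r+1)/j^r$. By multilinearity, $\max\mathcal S=\alpha_N\operatorname{val}([N])$.

Complete the set of intervals hit by $\xi_1,\dots,\xi_n$ at random to an $n$-subset $S$. By symmetry, $S$ is uniform. Given $S$, the points $\xi_1,\dots,\xi_r$ lie in distinct intervals with probability $\alpha_N$, and those intervals then form a uniform tuple from $S$. Label each $\xi_i$ by an optimal assignment for $S$. Theorem 2.1 gives
$$\alpha_n\alpha_N\,\mathbb E\operatorname{val}(S)\le\mathbb E\max\mathcal S_n\le\alpha_N\operatorname{val}([N])+5r3^{r/2}\|\phi\|/\sqrt n .$$
The upper bound follows, because $\alpha_j\ge\max(r!/r^r,1-r^2/j)$ for $j\ge r$, and $|\operatorname{val}([N])|\le\|\phi\|$.

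For payoffs bounded by one, $\|\phi\|^2\le q^r$. Replacing one element of $S$ changes $\operatorname{val}(S)$ by at most $2r/n$. Azuma's inequality gives the last assertion.

For Corollary 2.3, use labels $(s,t)\in\{0,1\}^2$ and the kernel $u(x,y)(st'+s't)/2$, whose norm is $\sqrt{5/2}\,\|u\|_2$. The two cut norms are the largest absolute values in $\mathcal S_n$ and $\mathcal S$. Apply Theorem 2.1. ∎

### A3. Proof of Theorem 2.4

Let $U_j$ be the step function obtained by averaging $U$ over products of level-$j$ dyadic cells. We do not set it to zero on the diagonal. It is bounded, and $\|U-U_j\|\to0$.

Fix $j$ and put $R(y)=(U-U_j)(y,\cdot)$. The map $y\mapsto U_j(y,\cdot)$ takes values $v_1,\dots,v_L$, one for each pair of a cell and a label. Their number $L$ and a bound $K$ on their norms do not depend on $n$ or $k$. By (4), with $z=g-g'$,
$$\mathbb E_\gamma(X_g-X_{g'})^2\le4\sum_{y\in Y}\langle R(y),z\rangle^2+8n\sum_{l\le L}\langle v_l,z\rangle^2. \tag{6}$$

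There is a second bound, which uses the fact that $\xi_i$ and $\xi_i'$ share a cell. Put
$$D^2=\frac1n\sum_{i,a}\|\Phi(\xi_i,a)-\Phi(\xi_i',a)\|^2 .$$
For $g\in\mathcal B$ we have $\mathbb E_\gamma X_g^2\le nD^2$, so the left side of (6) is at most $4nD^2$. Subtracting $U_k$ from $U$ does not change $D$. Hence $D^2\le2\|U-U_k\|_{\bar\lambda}^2$.

Combine the two bounds using $\min(a+b,c)\le a+\sqrt{bc}$:
$$\mathbb E_\gamma(X_g-X_{g'})^2\le4\sum_{y\in Y}\langle R(y),z\rangle^2+6nD\sum_{l\le L}|\langle v_l,z\rangle| .$$
The right side is the increment variance of the Gaussian process
$$2\sum_{y\in Y}\gamma_y\langle R(y),g\rangle+\sqrt{6nD}\sum_{l\le L}\beta_l(\langle v_l,g\rangle),$$
where the $\beta_l$ are two-sided Brownian motions, independent of each other and of the $\gamma_y$. Since $\mathbb E\sup_{|t|\le K}\beta_l(t)\le2\sqrt K$, Sudakov–Fernique gives
$$n^{-1/2}\,\mathbb E_\gamma\sup_gX_g\le2\|U-U_j\|_{\bar\lambda}+2L\sqrt{6KD}.$$
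By (1), (3) and Jensen's inequality,
$$\limsup_n\sqrt n\,\mathbb E\,d_H\big(\mathcal S(\mu_n),\mathcal S(\mu_{n,k})\big)\le C_r\|U-U_j\|+C_rL\sqrt{K\|U-U_k\|}.$$
Let $k\to\infty$, and then $j\to\infty$. ∎

## Appendix B: Proofs for Section 3

### B1. Two Preliminary Facts

**Localizing the objective.** Let $\chi$ be a smooth function with values in $[0,1]$. Choose it to have compact support in the open set of Assumption 1, and to equal one near the maximizers of $F$ in $\mathcal S$. Put $\tilde F=\chi F+(1-\chi)(\theta-1)$, with $\chi F=0$ where $\chi=0$.

By semicontinuity and compactness, $F$ and $\tilde F$ have the same maximum and the same maximizers on every compact set close enough to $\mathcal S$ in $d_H$. The growth condition is preserved, since $\theta-\tilde F\ge\min(\theta-F,1)$.

In the asymptotic proofs below, every set over which we maximize converges to $\mathcal S$ in probability. We therefore replace $F$ by $\tilde F$, applied to matrices divided by their sparsity parameter. In particular, $F$ is Lipschitz and has a uniformly continuous gradient.

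**Edge noise.** Put $\Xi=A/\rho_n-W_n$. Constants below may depend on $q$, $\|w\|_\infty$ and $F$.

**Lemma B.1.** *Suppose $d\ge1$.*

*(a) $\mathbb E\|\Xi\|_\square\le Cd^{-1/2}$. The same holds if the entries of $\Xi$ are multiplied by symmetric $\xi$-measurable weights in $[0,1]$.*

*(b) If $d\to\infty$, then $\|A-\rho_nW_n\|_\square\le4\sqrt{\hat\rho/n}$ with probability tending to one.*

*(c) Let $\sigma^0$ be a function of $\xi$. Then $|M(\Xi,\sigma^0)|=O_P((nd)^{-1/2})$. With probability tending to one, every $\sigma$ that differs from $\sigma^0$ on a fraction $t>0$ of the vertices satisfies*
$$|M(\Xi,\sigma)-M(\Xi,\sigma^0)|\le Ct\Big\{\sqrt{\Lambda_t/d}+\Lambda_t/d\Big\},\qquad \Lambda_t=\log(eq/t).$$

*Proof.* Let $T=\rho_n\sum_{i,j}(W_n)_{ij}$. The sum of $A-\rho_nW_n$ over a rectangle is, given $\xi$, a sum of independent centered terms bounded by two, with total variance at most $2T$. Bernstein's inequality and a union bound give
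$$P\big(n^2\|A-\rho_nW_n\|_\square>x\mid\xi\big)\le2\cdot4^n\exp\{-x^2/(4T+4x/3)\}.$$
The same bound holds with weights. Integrating it proves (a). For (b), take $x=3\sqrt{nT}$, and note that $T/(nd)\to1$ and $\hat\rho/\rho_n\to1$ in probability.

The first claim in (c) is a variance bound. For the second, put $s=tn$. Each entry of the difference, multiplied by $nd$, is a sum of independent centered terms bounded by two, with total variance at most $Csd$. By Bernstein's inequality, its absolute value exceeds $Cs(\sqrt{d\Lambda_t}+\Lambda_t)$ with probability at most $2e^{-3s\Lambda_t}$. There are at most $e^{s\Lambda_t}$ such labelings, and $s\Lambda_t\ge\log n$. A union bound over labelings, entries and $s\le n$ completes the proof. ∎

### B2. Proof of Theorem 3.1

**Step 1: Hard and soft maxima agree to first order.** For each $\delta>0$ there is a constant $C_\delta$ such that
$$F(s+z)\ge F(s)+\nabla F(s)\cdot z-\delta|z|-C_\delta|z|^2\quad\text{for all }s,z.$$
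Round a maximizer in $\mathcal S(\mu_n)$ as in Step 6 of A1. The linear term has mean zero, and (5) controls the other two terms. Since $\delta$ is arbitrary,
$$\max_{\mathcal S_n}F=\max_{\mathcal S(\mu_n)}F+o_P(n^{-1/2}). \tag{7}$$

**Step 2: The limit for a fixed histogram.** Fix $k$. Let $\mu^p$ have density $2^kp_I$ on each level-$k$ cell $I$, so that $\mu=\mu^{p^0}$ with $p^0_I=2^{-k}$. The quantity $\Gamma(f,\mu^p)$ is a polynomial in $p$ whose coefficients are weakly continuous in $f$. Hence $H(p,f)=F(\Gamma(f,\mu^p))$ and $\nabla_pH$ are jointly continuous, and $f$ ranges over a compact set. Under these conditions, Danskin's theorem states that
$$\max_fH(p^0+z,f)=\theta+\max_{f\in\mathcal M}\nabla_pH(p^0,f)\cdot z+o(|z|).$$

For $f\in\mathcal M$, first-order optimality gives $\int\sum_a(f_a'-f_a)h_f(\cdot,a)\,d\mu\le0$ for every soft $f'$. Thus $\sum_af_ah_f(\cdot,a)=\psi_f$ almost everywhere, and
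$$\partial_{p_I}H(p^0,f)=2^k\int_I\psi_f\,d\mu .$$
Let $E_k$ denote averaging over level-$k$ cells. The multinomial central limit theorem now gives
$$\sqrt n\Big(\max_{\mathcal S(\mu_{n,k})}F-\theta\Big)\rightsquigarrow Z_k:=\max_{f\in\mathcal M}\mathbb G(E_k\psi_f). \tag{8}$$

**Step 3: Refine the histogram.** Let $\mathcal G_k$ be generated by the variables $\mathbb G(\mathbb 1_I)$ for level-$k$ cells. Then $\mathbb G(E_k\psi)=\mathbb E[\mathbb G(\psi)\mid\mathcal G_k]$, which converges almost surely to $\mathbb G(\psi)$. The supremum defining $Z_k$ is unchanged when restricted to the countable family that defines $Z$. Hence $\liminf Z_k\ge Z$ almost surely.

Theorems 2.1 and 2.4, together with (8) and Fatou's lemma, show that $\limsup_k\mathbb E|Z_k|<\infty$. Therefore $\mathbb EZ^+<\infty$. Since $Z$ is bounded below by a Gaussian variable, it is integrable. It follows that $Z_k\le\mathbb E[Z\mid\mathcal G_k]\to Z$, and so $Z_k\to Z$ almost surely.

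By (7) and Theorem 2.4, $\sqrt n(\max_{\mathcal S_n}F-\theta)$ differs from the left side of (8) by a term that vanishes in probability as first $n$ and then $k$ tend to infinity. The theorem follows. ∎

### B3. Proof of Theorem 3.2

Put $\bar\theta_n=\Theta(W_n)$ and $Q_n(\sigma)=F(\pi(\sigma),M(W_n,\sigma))$. Apply the first claim of Lemma B.1(c) to a maximizer of $Q_n$. Whenever $d\to\infty$, this gives
$$\hat\theta_n\ge\bar\theta_n-o_P(n^{-1/2}). \tag{9}$$
Let $\hat\sigma$ be optimal for $A$, and put $\zeta=|M(\Xi,\hat\sigma)|$. Then
$$\hat\theta_n-C\zeta\le Q_n(\hat\sigma)\le\bar\theta_n. \tag{10}$$
By Theorem 3.1, it suffices to prove that $\zeta=o_P(n^{-1/2})$.

Fix finitely many maximizers $f^1,\dots,f^L$. Let $t_l$ be the fraction of vertices on which $\hat\sigma$ differs from the labeling $(f^l(\xi_i))_i$, and put $t=\min_lt_l$. Append to $U$ the coordinates $1-\{f^l_a(x)+f^l_c(y)\}/2$. Their population values are $\operatorname{dist}(f,f^l)$. Theorem 2.1, applied to the enlarged kernel, supplies a soft labeling $\hat f$ with
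$$|F(\Gamma(\hat f))-Q_n(\hat\sigma)|+\max_l|\operatorname{dist}(\hat f,f^l)-t_l|=O_P(n^{-1/2}). \tag{11}$$
Combining (9)–(11) with $\bar\theta_n-\theta=O_P(n^{-1/2})$ gives
$$\theta-F(\Gamma(\hat f))\le O_P(n^{-1/2})+C\zeta. \tag{12}$$

**Condition A.** For hard $f^*$, the map $f\mapsto\operatorname{dist}(f,f^*)$ is weakly continuous. Weak convergence to a hard labeling is therefore convergence in $L^1$. It follows that $\mathcal M$ is compact in $L^1$, and that every maximizing sequence approaches $\mathcal M$ in $L^1$.

Take the $f^l$ to be a $\delta$-net of $\mathcal M$. Lemma B.1(a) gives $\zeta=o_P(1)$, so (11) and (12) imply $t\le\delta+o_P(1)$. By Lemma B.1(c),
$$\sqrt n\,\zeta\le C\delta\sqrt{\log(eq/\delta)}+o_P(1),$$
where $C$ does not depend on $\delta$. Let $\delta\to0$.

**Condition B.** Take the $f^l$ to be all of $\mathcal M$. Put $u=n^{1/(2\kappa)}t$ and $\epsilon_n=\{\log n/(\rho_nn^{1/\kappa})\}^{1/2}$, which tends to zero. Lemma B.1(c) gives
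$$\sqrt n\,\zeta\le C\epsilon_nu+o_P(1).$$
The growth condition, (11) and (12) give $u^\kappa\le O_P(1)+C\epsilon_nu$. Since $\kappa\ge1$, we obtain $u=O_P(1)$, and hence $\sqrt n\,\zeta=o_P(1)$. ∎

### B4. Proof of Proposition 3.6

Here $F$ is the original modularity objective. It is bounded on nonnegative matrices $M$, and Lipschitz on those whose entries sum to at least $1/2$. By Theorem 2.1 and Lemma B.1(a), the set of pairs $(\pi(\sigma),M(A/\rho_n,\sigma))$ has expected Hausdorff distance at most $C_qd^{-1/2}$ from $\mathcal S$. This proves the upper bound.

The lower bound is the standard second moment calculation for two blocks (see Mossel, Neeman and Sly, 2015). Compare $w_0=1$ with $w_1(x,y)=1+\delta s(x)s(y)$, where $s=\pm1$ on the two halves of $[0,1]$ and $\delta=1/(2\sqrt d)$. Then $\theta(w_0)=0$ and $\theta(w_1)\ge\delta/2$.

Put $z=\rho_n\delta^2/(1-\rho_n)\le1/(3n)$. With independent random signs $\epsilon_i$, the chi-square divergence between the two graph laws satisfies
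$$1+\chi^2=\mathbb E\prod_{i<j}(1+z\epsilon_i\epsilon_j)\le\mathbb E\exp\Big\{\frac z2\Big(\sum_i\epsilon_i\Big)^2\Big\}\le(1-nz)^{-1/2}\le\sqrt{3/2}.$$
Their total variation distance is thus below $1/2$. Le Cam's two-point bound completes the proof. ∎

## Appendix C: Proof of Theorem 4.1

The hypotheses imply $d\to\infty$. Theorem 3.1 and Lemma B.1(a) give $\hat\theta_n-\theta=O_P(d^{-1/2})$.

**Step 1: The denoised matrix.** Put $\hat W=\hat P/\rho_n$ and $\Delta=\hat W-W_n$. By Lemma B.1(b), $\rho_nW_n$ is feasible with probability tending to one. On that event $\|\hat W\|_2\le\|W_n\|_2$, and $\|\Delta\|_\square=O_P(d^{-1/2})$.

Let $w_k$ be the level-$k$ dyadic average of $w$. Using the inner product associated with $\|\cdot\|_2$, and splitting $W_n$ into $w_k[\xi]$ and a remainder, we get
$$\|\Delta\|_2^2\le-2\langle\Delta,W_n\rangle\le2\cdot4^k\|w\|_\infty\|\Delta\|_\square+2\|\Delta\|_2\{\|w-w_k\|_2+o_P(1)\}.$$
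Since $k$ is arbitrary, $\|\Delta\|_2=o_P(1)$.

**Step 2: The subsampling distribution.** Apply Corollary 2.2 to $\Delta$ and to $-\Delta$, with the four labels used for Corollary 2.3. Averaging over $b$-subsets $S$ gives
$$\sqrt b\;\mathbb E_S\|\Delta[S]\|_\square\le C\big(\sqrt b\,\|\Delta\|_\square+\|\Delta\|_2\big)=o_P(1),$$
because $b=o(d)$. Hence $\sqrt b\,\mathbb E_S|\Theta(\hat W[S])-\Theta(W_n[S])|=o_P(1)$. We also have $\sqrt b(\hat\theta_n-\theta)=o_P(1)$.

It therefore suffices to consider the fraction of subsets for which $\sqrt b\{\Theta(W_n[S])-\theta\}\le t$. This is a U-statistic of order $b$ in the independent variables $\xi_i$, so its variance is at most $b/n$. By Theorem 3.1, its mean tends to $J(t)$ at continuity points. This proves **i**.

**Step 3: The held-out value.** Put $p_{ij}=\rho_nw(\xi_i,\xi_j)/2$. Given $\xi$ and $A^{(1)}$, the entries $A^{(2)}_{ij}$, $i<j$, are independent Bernoulli variables with means
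$$\frac{p_{ij}(1-A^{(1)}_{ij})}{1-p_{ij}}=p_{ij}-\frac{p_{ij}}{1-p_{ij}}\big(A^{(1)}_{ij}-p_{ij}\big).$$
After multiplication by $2/\rho_n$, the last term has cut norm $O_P(\rho_nd^{-1/2})$, by the weighted form of Lemma B.1(a). This is $o_P(n^{-1/2})$, since $\rho_n\to0$.

The labeling $\check\sigma$ is a function of $A^{(1)}$, and each entry of $M(2A^{(2)}/\rho_n,\check\sigma)$ has conditional variance $O(1/(nd))$. Therefore
$$\check\theta_n=Q_n(\check\sigma)+o_P(n^{-1/2})\le\bar\theta_n+o_P(n^{-1/2}). \tag{13}$$

**Step 4: Coverage.** Put $T_n=\sqrt n(\bar\theta_n-\theta)$, so that $T_n\rightsquigarrow Z$. By (13), $\theta$ can lie below $I_n$ only if
$$T_n+o_P(1)>\hat c(1-\alpha/2)+\eta .$$
By (9), it can lie above $I_n$ only if
$$T_n+o_P(1)<\hat c(\alpha/2)-\eta .$$
By **i**, each event has limiting probability at most $\alpha/2$ when $\eta>0$. If $J$ is continuous, then $J(\hat c(\beta))\to\beta$ in probability. Each event then has limiting probability exactly $\alpha/2$ when $\eta=0$.

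**Step 5: Length.** The graph $A^{(1)}$ follows the graphon model with sparsity $\rho_n/2$. Lemma B.1(a) gives $Q_n(\check\sigma)=\bar\theta_n+O_P(d^{-1/2})$, and the quantiles are tight by **i**. This completes the proof of **ii**.

Under the hypotheses of **iii**, the proof in B3 applies to both $A$ and $A^{(1)}$. Together with (13), it shows that $\hat\theta_n$ and $\check\theta_n$ both equal $\bar\theta_n+o_P(n^{-1/2})$. The length is then $O_P(n^{-1/2})$, and the necessary conditions for noncoverage in Step 4 become equivalences. This proves **iii**. ∎
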